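# Sharp anomalous regularization and Richardson dispersion from every initial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ and $\alpha\in(0,1)$ we construct two deterministic divergence-free fields in $C^\alpha(\mathbb R\times\mathbb T^d)$. From every initial time, and uniformly in the diffusivity, both obey Richardson's law and regularize all $L^2$ data to exactly the Obukhov–Corrsin exponent $(1-\alpha)/2$ in mean square. The first is a total anomalous dissipator. The second maps measures instantly into $C^\beta$, for any prescribed $\beta<(1-\alpha)/2$. Thus the Obukhov–Corrsin threshold is sharp in $L^\infty_tC^\beta_x$ for all $\alpha\in(0,1)$.

## 1. Introduction

Fix $d\ge2$ and $\alpha\in(0,1)$. For a divergence-free field $V$ on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$ and $\kappa\in(0,1]$, consider
$$\partial_t\theta+V\cdot\nabla\theta=\kappa\Delta\theta,\qquad dX_t=V(t,X_t)\,dt+\sqrt{2\kappa}\,dW_t .$$

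### Previous results

Hess-Childs and Rowan [HR] constructed $V\in L^\infty_tC^\alpha_x$ in two dimensions such that solutions started at time $0$ have:

- total dissipation, $\|\theta(1)\|_1\le C\kappa^{(1-\alpha)^2/12}\|\theta(0)\|_{TV}$ for mean-zero data;
- Richardson dispersion;
- a $\kappa$-uniform bound in $L^2_tH^{\gamma(1-\alpha)^2}_x$ for $L^2$ data, with a small $\gamma>0$.

They asked for regularization up to the exponent $(1-\alpha)/2$, and for results from every initial time. The best related results we know are the following.

- Fefferman and Mayboroda [FM] proved Richardson's law and anomalous dissipation for a time-homogeneous random $C^\alpha$ field, on average over the field. For the same model, De Lellis [DL] bounded $\mathbb E\|\theta\|^2_{L^2_tH^\gamma_x}$ for each deterministic $L^2$ datum. Here $\gamma<(1-\alpha)/2$, and a parameter of the model depends on $\gamma$.
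- Burczak, Székelyhidi and Wu [BSW], building on Armstrong and Vicol [AV], obtained anomalous dissipation with uniform $L^\infty_tC^\beta_x$ bounds for $\alpha+2\beta<1$. Their bound requires $\alpha<1/3$, a special sequence of diffusivities, and data smoother than $H^{1+\beta}(\mathbb T^2)$.
- For general $\alpha$, subcritical Hölder bounds for smooth data were known in time-integrated norms [CCS, EL].

Anomalous regularization is also known for white-in-time fields [GGM, DGP] and for random drifts of negative regularity [ABK].

### New results

Put $\mathcal L=\sqrt{\kappa(t-s)}+(t-s)^{1/(1-\alpha)}$ and
$$\omega_r(f)=\sup_{|h|\le r}\|f(\cdot+h)-f\|_\infty,\qquad \Omega_r(f)=\sup_{|h|\le r}\|f(\cdot+h)-f\|_{L^2(\mathbb T^d)}.$$
Let $X,X'$ be independent tracers started from $x,x'$ at time $s$. We consider three properties:
$$\|\theta(t)\|_\infty\le C\mathcal L^{-d}\|\theta(s)\|_{TV},\tag{D}$$
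$$C^{-1}(|x-x'|^2+\mathcal L^2)\le \mathbb E|X_t-X'_t|^2\le C(|x-x'|^2+\mathcal L^2),\tag{R}$$
$$\int_s^{s+1}\Omega_r(\theta(\sigma))^2\,d\sigma\le Cr^{1-\alpha}\|\theta(s)\|_2^2\qquad(r>0).\tag{OC}$$
These, and the estimates in the theorems, are asserted for **all** $\kappa\in(0,1]$, **all** $s<t\le s+1$ and **all** data. Constants depend only on $V$.

**Theorem 1.** For every $p>0$ there is a time-periodic divergence-free $V\in C^\alpha(\mathbb R\times\mathbb T^d)$ satisfying (D), (R), (OC) and, for mean-zero data,
$$\|\theta(s+1)\|_\infty\le C\kappa^p\|\theta(s)\|_{TV}.$$

**Theorem 2.** For every $\beta\in(0,\frac{1-\alpha}2)$ there is a time-periodic divergence-free $V\in C^\alpha(\mathbb R\times\mathbb T^d)$ satisfying (D), (R), (OC) and
$$[\theta(t)]_{C^\beta}\le C\min\big\{[\theta(s)]_{C^\beta},\ \mathcal L^{-\beta}\|\theta(s)\|_\infty,\ \mathcal L^{-\beta-d}\|\theta(s)\|_{TV}\big\}.\tag{1.1}$$
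Moreover, mean-zero data dissipate on every time interval: $\|\theta(t)\|_2^2\le(1-c\mathcal L^2)\|\theta(s)\|_2^2$.

Property (OC) is an endpoint Besov bound. It implies a bound in $L^2_tH^\gamma_x$ for all $\gamma<(1-\alpha)/2$ at once. Theorem 1 therefore strengthens all three statements of [HR] and answers both questions. Unlike [FM, DL], it involves no averaging over fields, and it attains the endpoint.

Theorem 2 removes the restrictions of [BSW] on $\alpha$, on $\kappa$ and on the data. Its field depends on $\beta$, and we claim neither the Hölder endpoint nor total dissipation for it.

**Sharpness.** Let $\theta_r$ be $\theta$ mollified at scale $r$. The commutator estimate of [CET] gives $|\frac d{dt}\|\theta_r\|_2^2|\le C(r^{\alpha-1}+\kappa r^{-2})\Omega_r(\theta)^2$. So for $r\ge\kappa^{1/(1+\alpha)}$ the integral in (OC) is at least
$$cr^{1-\alpha}\big(\|\theta_r(s)\|_2^2-\|\theta(s+1)\|_2^2\big).$$
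For both fields and each mean-zero datum, (OC) is thus two-sided for all small $r$ in this range. In particular $\beta>(1-\alpha)/2$ is impossible.

Inserting small eddies in regularly reset Lagrangian coordinates is an idea of [AV]. Approximating cell averages by flows tangent to the cells is an idea of [HR].

## 2. Common tools

### 2.1 Markov operators and frames

We construct a field $u$ and set $V(t,x)=-u(-t,x)$. Fields and tracers are lifted to $\mathbb R^d$ when convenient. Let $P_{s,t}f(x)=\mathbb E[f(X_t)\mid X_s=x]$ for the tracer with drift $u$, and write $P_I$ when $I=[s,t]$. Then $P_{s,t}=P_{s,\sigma}P_{\sigma,t}$, Lebesgue measure is invariant, and $\theta(t)=P_{-t,-s}\theta(s)$. So it suffices to estimate $P$.

For two tracers in a $C^\alpha$ field and any $\sigma\in[s,t]$, the quantity $M=\sup_{[s,t]}|X-X'|$ is at most $|X_\sigma-X'_\sigma|+\sqrt{2\kappa}\operatorname{osc}(W-W')+C(t-s)M^\alpha$. Hence
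$$M\le C\big(|X_\sigma-X'_\sigma|+\sqrt\kappa\operatorname{osc}_{[s,t]}(W-W')+(t-s)^{1/(1-\alpha)}\big).$$
Taking $\sigma=s$ gives the upper bound in (R), and also
$$\omega_r(P_{s,t}f)\le C\omega_r(f)\qquad(r\ge\mathcal L).\tag{2.1}$$
Taking $\sigma=t$ gives $|x-x'|^2\le C(\mathbb E|X_t-X_t'|^2+\mathcal L^2)$. Property (D) bounds the density of $X_t$, so it gives $\mathbb E|X_t-X'_t|^2\ge c\mathcal L^2$. Thus **(D) implies (R)**.

A *frame* is a family of volume-preserving diffeomorphisms with $\partial_t\Theta_t=u'(t,\Theta_t)$ for a smooth field $u'$. Working *in the frame* means using $Y_t=\Theta_t^{-1}X_t$ in place of $X_t$. Then $f_\sigma=P_{\sigma,t}f$ solves
$$\partial_\sigma f+w\cdot\nabla f+\kappa\nabla\cdot(\mathbf a\nabla f)=0,\qquad w=\Theta^{-1}_*(u-u'),\quad \mathbf a=(D\Theta^TD\Theta)^{-1},\tag{2.2}$$
where $\Theta_*v=(D\Theta\,v)\circ\Theta^{-1}$. The drift $w$ is divergence-free. Grönwall's inequality gives
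$$|Y_t-Y_s|\le \operatorname{Lip}(\Theta_t^{-1})\,e^{\int_s^t\|\nabla u'\|_\infty}\Big(\int_s^t\|u-u'\|_\infty+\sqrt{2\kappa}\operatorname{osc}_{[s,t]}W\Big).\tag{2.3}$$

### 2.2 Nested eddies

A *schedule* with parameters $\lambda,\Gamma,n\ge1$ is a countable family of compact time intervals $K$, called *windows*. Each has a size $\ell_K\le1$ and a smooth divergence-free field $v_K$ on $\mathbb T^d$, supported in time in the interior of $K$. We require:

1. $K$ is cut into $n$ equal *slots*, of length between $(\ell_K/\lambda)^{1-\alpha}$ and twice that.
2. If two windows overlap, then one of them, $K$, lies in a slot of the other, $K'$, and $\ell_K\le\ell_{K'}/\lambda$.
3. In the sup norm,
$$\ell_K^{-1}\|v_K\|+\|\nabla v_K\|+\lambda^{-1}\ell_K\|\nabla^2v_K\|+|K|\ell_K^{-1}\|\partial_tv_K\|\le\Gamma/|K|.$$

Define fields $u_K$ on $K$ recursively, starting from the maximal windows, where $u_K=v_K$. The frame of a slot of $K$ is the flow of $u_K$ that equals the identity at the start of the slot. For an interval $I$, let $\Xi^I$ be the frame of the smallest slot containing $I$, or the identity if there is none. If $K'$ is the smallest window strictly containing $K$, put $u_K=u_{K'}+\Xi^K_*v_K$.

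The *field of the schedule* is $\sum_K\Xi^K_*v_K$.

**Lemma 3.** If $\lambda$ and $n/\Gamma$ exceed a dimensional constant, the field of the schedule is divergence-free and lies in $C^\alpha(\mathbb R\times\mathbb T^d)$. For each slot $I$ of a window $K$,
$$|I|\,\|\nabla u_K\|_\infty+\|D\Xi^I-\mathrm{Id}\|_\infty\le C_d\Gamma/n\le\tfrac12.\tag{2.4}$$

*Proof.* We prove (2.4) inductively, together with $\|\nabla u_K\|\le2C_1\Gamma/|K|$ and $\|D^2\Xi^I\|\le\lambda/\ell_K$.

By induction $\Xi^K$ is $2$-bi-Lipschitz and $\|D^2\Xi^K\|\le1/\ell_K$. So $\|\nabla(\Xi^K_*v_K)\|\le C_1\Gamma/|K|$ for a dimensional constant $C_1$. Since $|K|\le|K'|/n$, the bound on $\nabla u_K$ follows, and Grönwall's inequality gives (2.4).

If $I$ starts at $t_0$ and $S_{t_0,t}$ is the flow of $v_K$, then $\Xi^I_t=\Xi^K_t\circ S_{t_0,t}\circ(\Xi^K_{t_0})^{-1}$. Hence
$$\|D^2\Xi^I\|\le C_d(1+\lambda\Gamma/n)/\ell_K\le\lambda/\ell_K,$$
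which closes the induction.

We have $\partial_t(\Xi^K_*v_K)=\Xi^K_*\partial_tv_K-[u_{K'},\Xi^K_*v_K]$. So each summand has size $O(\ell_K^\alpha)$ and space-time gradient $O(\ell_K^{\alpha-1})$. The windows active at any one time have lacunary sizes. The increment of the field over a space-time distance $h$ is therefore at most $C\sum\min(\ell_K^\alpha,h\ell_K^{\alpha-1})\le Ch^\alpha$, where the sum runs over two lacunary sequences. ∎

On a window $K$, let $S_t$ be the flow of $v_K$ from the start of $K$. We also write $S_tf=f\circ S_t$. Given a frame $\Theta$, call $\Theta_t\circ S_t$ the *moving frame*, and denote its Markov operators by $Z$. In the frame $\Theta$,
$$P_{s,t}=S_s^{-1}Z_{s,t}S_t,\qquad P_K=ZS,\tag{2.5}$$
where $Z=Z_K$ and $S$ is the final map.

## 3. Proof of Theorem 1

### 3.1 Construction

**Lemma 4.** For each integer $M\ge1$ there is a smooth divergence-free $v$, compactly supported in $(0,1)\times(0,1)^d$, whose time-one map satisfies $|\Phi(Q)\cap Q'|=|Q||Q'|$ for all open grid cubes $Q,Q'\subset(0,1)^d$ of side $1/M$.

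We call $v$ an *$M$-mixer*.

*Proof.* Since $d\ge2$, compactly supported divergence-free flows can move finitely many distinct points to any distinct targets, one at a time along arcs avoiding the others. So some such flow has a time-one map $\Psi$ for which every $U_{QQ'}=\Psi(Q)\cap Q'$ is nonempty.

Choose a smooth $\varrho>0$ with $\varrho-1$ compactly supported in $\bigcup U_{QQ'}$ and $\int_{U_{QQ'}}\varrho=|Q||Q'|$. Then $\varrho-1$ has zero integral on each of the connected open sets $\Psi(Q)$ and $Q'$. Thus $\varrho-1=\nabla\cdot F_1=\nabla\cdot F_2$, with smooth $F_1,F_2$ compactly supported in $\bigcup\Psi(Q)$ and $\bigcup Q'$ respectively.

As in Moser's argument [Mo], the flow $\chi^i_s$ of $-F_i/\varrho_s$ carries Lebesgue measure to $\varrho_s=1+s(\varrho-1)$. So $(\chi^2_s)^{-1}\chi^1_s$ is a compactly supported volume-preserving isotopy. Put $\Phi=(\chi_1^2)^{-1}\chi^1_1\Psi$. Since $\chi^1$ preserves each $\Psi(Q)$ and $\chi^2$ preserves each $Q'$, we get $|\Phi(Q)\cap Q'|=\int_{U_{QQ'}}\varrho$. ∎

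Fix a large integer $A=A(d,\alpha)$, in particular with $A^{(1-\alpha)/2}\ge8$. Put $\ell_j=A^{-j}$, $\tau_j=\ell_j^{1-\alpha}$ and $\lambda=A^G$, where $G$ is chosen last. Let $\Pi_j$ be averaging over the grid cubes of side $\ell_j$, and let $\Sigma_j$ be the union of their faces.

A *$j$-cycle* is an interval of length in $[\tau_j,2\tau_j]$, each half of which is divided as
$$\text{subcycle, rest, window, rest, subcycle.}$$

- Each subcycle is a $(j+1)$-cycle of length $\tau_{j+1}$.
- Each window has size $\ell_j$ and consists of $n$ slots, which are $(j+G)$-cycles of length $\tau_{j+G}$.
- The four rests have equal length, at least $\tau_j/8$. Each is tiled by $(j+G)$-cycles.

Start with the intervals $[i,i+1]$, $i\in\mathbb Z$, as $0$-cycles, all subdivided in the same way. Cycles reached from these by passing only to subcycles are *primary*, as are their rests and windows. All others are *secondary*.

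A window $K=[t_0,t_1]$ of size $\ell_j$ carries the field $v_K=\ell_j|K|^{-1}v((t-t_0)/|K|,x/\ell_j)$, where $v$ is a periodized $A^k$-mixer. We use one mixer for primary windows and another for secondary windows. Thus
$$\Pi_iS\Pi_i=\Pi_j\qquad(j\le i\le j+k).\tag{3.1}$$

The secondary windows form a schedule; let $\bar u$ be its field. On a primary window $K$, let $F_t$ be the flow of $v_K$ and put $u=v_K+F_*\bar u$. At other times put $u=\bar u$ and $F_t=\mathrm{id}$.

On a rest or window of a primary $j$-cycle, each secondary $v_{K'}$ vanishes on $\Sigma_{j+G}$. Inductively, each slot frame there fixes $\Sigma_{j+G}$ pointwise. So on these intervals
$$\text{every summand of }\bar u\text{ vanishes on }\Sigma_{j+G}.\tag{3.2}$$
In particular $|\bar u|=O(\ell_j^\alpha)$ there. On a primary window, $F^{\pm1}$ are uniformly Lipschitz in $(t,x)$, and $DF$ is $O(1/\ell_j)$-Lipschitz. Hence $u$ is uniformly $C^\alpha$ on the primary rests and windows. It vanishes outside their interiors, so $u\in C^\alpha$.

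The frame of a primary cycle is the identity. The frame of a secondary cycle $I$ is $F\circ\Xi^I$. Subcycles share the frame of their parent. In these frames $\Lambda^{-1}\le\mathbf a\le\Lambda$, where $\Lambda=1$ for primary cycles, and for secondary cycles $\Lambda$ depends only on the primary mixer.

**Order of choices.** Section 3.3 specifies an integer $k(\Lambda)$, depending only on $\Lambda,d,\alpha$. Choose the primary mixer with $k=k(1)$. This fixes the secondary $\Lambda$; choose the secondary mixer with $k=k(\Lambda)$. Then fix $\Gamma$ and $n$ as in Lemma 3. Finally take $G$ large.

In this section $C$ depends only on $d,\alpha$. Constants $C_*$ may depend on every choice except $G$, and constants $C_G$ may also depend on $G$. We may assume that $\kappa$ is small. Otherwise the theorem follows from the energy identity and Nash's bound [Na],
$$\|P_{s,t}\|_{L^1\to L^2}+\|P_{s,t}\|_{L^2\to L^\infty}\le C\big(1+(\kappa(t-s))^{-d/4}\big).\tag{3.3}$$

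### 3.2 Leakage between cells

Let $\operatorname{lk}_i(P)=\max_Q\|P1_Q-1_Q\|_1/(2|Q|)$, over grid cubes $Q\subset\mathbb R^d$ of side $\ell_i$. This is the largest probability of ending outside a cube after starting uniformly in it. It is subadditive under products.

If $g=\Pi_ig$ and $Y$ is stationary on $\mathbb T^d$, then $\mathbb E|g(Y_t)-g(Y_s)|^2\le4\operatorname{lk}_i(P_{s,t})\|g\|_2^2$. Hence, in the operator norm of $L^2(\mathbb T^d)$, which we use throughout this section,
$$\|P\Pi_i-\Pi_i\|,\ \|\Pi_iP-\Pi_i\|\le2\operatorname{lk}_i(P)^{1/2}.\tag{3.4}$$

**Lemma 5.** For (2.2) with $\mathbf a\le\Lambda$, and any $h>0$,
$$\ell_i\operatorname{lk}_i(P_{s,t})\le C\Big(h+\frac{\Lambda\kappa(t-s)}h+\int_s^t\sup_{\operatorname{dist}(x,\Sigma_i)\le h}|w|\Big).$$

*Proof.* Assume $h<\ell_i/4$, since otherwise the claim is trivial. Put $f_\sigma=P_{\sigma,t}1_Q$, $q=\langle1_Q,1_Q-f_s\rangle$ and $\chi=\min(1,\operatorname{dist}(\cdot,Q^c)/h)$. Up to an error $Ch\ell_i^{d-1}$, the number $q$ equals
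$$\langle\chi,f_t-f_s\rangle=\int_s^t\big(\langle w\cdot\nabla\chi,f_\sigma\rangle+\kappa\langle\mathbf a\nabla\chi,\nabla f_\sigma\rangle\big)\,d\sigma .$$
The energy identity gives $2\kappa\int\langle\mathbf a\nabla f,\nabla f\rangle=|Q|-\|f_s\|_2^2\le2q$. So the second term contributes at most $q/2+\Lambda\kappa(t-s)\|\nabla\chi\|_2^2/2$. Conclude using $0\le f\le1$, $\|\nabla\chi\|_1\le C\ell_i^{d-1}$ and $\|\nabla\chi\|_2^2\le C\ell_i^{d-1}/h$. ∎

Fix one type of cycle, primary or secondary, and put $\mu_j=\sqrt{\Lambda\kappa\tau_j}/\ell_j$. A $j$-cycle $I$ contains at most $4\tau_j/\tau_{j'}$ windows of size $\ell_{j'}$. Summing over $j'\ge j$ gives
$$\sum_{K\subset I}\int\|v_K\|_\infty\le C_*\ell_j.\tag{3.5}$$
The same sum over a rest of $I$ is at most $C_*\lambda^{-\alpha}\ell_j$.

*Windows.* In the moving frame of a window of $I$, we have $\mathbf a\le C_*$ and $\int\|w\|_\infty\le C_*\ell_j/\lambda$, by (3.5) on each slot. The window has length $n\lambda^{\alpha-1}\tau_j$. Lemma 5 gives, for all $i$,
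$$\ell_i\operatorname{lk}_i(Z_{s,t})\le C_*\ell_j\big(\lambda^{-(1-\alpha)/2}\mu_j+\lambda^{-1}\big).\tag{3.6}$$

*Rests.* In the frame of $I$, each maximal window $K'$ inside a rest contributes exactly $v_{K'}$ to $w$, and $v_{K'}$ vanishes on $\Sigma_{j+G}$. If $K'$ has size $\ell_{j'}$, the windows strictly inside it contribute at most $C_*\ell_{j'}/\lambda$ to $\int\|w\|_\infty$. For $i\le j+1$, the integral in Lemma 5 is therefore at most
$$C_*\sum_{j'\ge j+G}\frac{\tau_j}{\tau_{j'}}\Big(\min(h,\ell_{j'})+\frac{\ell_{j'}}\lambda\Big)\le C_*\tau_j\min(h,\ell_j/\lambda)^\alpha+C_*\frac{\ell_j}\lambda .$$

Take $h=\mu_j\ell_j$. For large $G$ and $i\le j+1$, the operators on parts of rests, and the operators $Z_{s,t}$, then satisfy
$$\ell_i\operatorname{lk}_i\le\ell_j\delta_j,\qquad \delta_j:=C\mu_j+C_*\min(\mu_j,\lambda^{-1})^\alpha+C_*\lambda^{-1}.\tag{3.7}$$
The first constant does not depend on the mixers.

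*Cycles.* Let $x_j$ be the supremum of $\ell_i\operatorname{lk}_i(P_{s,t})$ over $i\le j$ and subintervals of $j$-cycles. The maps $S_t$ preserve the cells, so (2.5) gives $x_j\le4x_{j+1}+6\ell_j\delta_j$. We also have $\ell_{j+1}\delta_{j+1}\le\ell_j\delta_j/8$. By Lemma 5 and (3.5), $4^jx_j\le C_*4^j(\ell_j+\sqrt{\tau_j})\to0$. Hence
$$\operatorname{lk}_j(P_{s,t})\le12\delta_j\qquad\text{for }[s,t]\text{ in a }j\text{-cycle}.\tag{3.8}$$

For primary cycles, $w=\bar u$ on rests and in moving frames. By (3.2), $|w|\le C_Gh^\alpha$ within distance $h$ of the grid. The same argument then shows that
$$\text{for primary cycles, (3.7) and (3.8) also hold with }\delta_j=C_G(\mu_j+\mu_j^\alpha).\tag{3.9}$$

### 3.3 Cycles are close to projections

Let $\varepsilon_j=\sup\|P_I-\Pi_j\|$ over $j$-cycles of the fixed type, each in its frame. A half-cycle has operator $H=BRZSR'B'$, where $B,B'$ belong to subcycles and $R,R'$ to rests. By (3.1), (3.4) and (3.7) with $i=j+1$,
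$$\|H-\Pi_j\|\le2\varepsilon_{j+1}+6\sqrt{A\delta_j}.$$
For the two halves,
$$HH'-\Pi_j=(H-\Pi_j)(H'-\Pi_j)+(H\Pi_j-\Pi_j)+(\Pi_jH'-\Pi_j).\tag{3.10}$$
With (3.8), this gives
$$\varepsilon_j\le8\varepsilon_{j+1}^2+72A\delta_j+14\sqrt{\delta_j}.\tag{3.11}$$

Put $\eta=A^{-d}$. By (3.7) there is $\mu_*=\mu_*(d,\alpha)\in(0,1)$ such that, for large $G$, we have $A\delta_j\le(\eta/100)^2$ whenever $\mu_j\le\mu_*$. Let $j_*$ be the largest $j$ with $\mu_j\le\mu_*$. Then $\mu_{j_*}\ge\mu_*/A$.

**Lemma 6.** For a suitable $k(\Lambda)$ and large $G$, we have $\varepsilon_j\le\eta$ for all $j\le j_*$.

*Proof.* By (3.11) it suffices to treat $j=j_*$. Let $[s,t]$ be a rest, and put $f_\sigma=P_{\sigma,t}f$ with $\|f\|_2=1$. Fix $\vartheta\in(0,1)$. Since $\kappa\int\|\nabla f_\sigma\|_2^2\le\Lambda/2$, there is a $\sigma$ with
$$\sigma-s\ge\vartheta(t-s),\qquad \kappa(\sigma-s)\|\nabla f_\sigma\|_2^2\le\Lambda/\log(1/\vartheta).$$
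The energy estimate for the difference between the solution and the fixed function $f_\sigma$ gives
$$\|f_s-f_\sigma\|_2\le\Big(2\int_s^t\|w\|_\infty+\sqrt{\Lambda\kappa(\sigma-s)}\Big)\|\nabla f_\sigma\|_2 .$$
The square root is at least $\sqrt{\vartheta/8}\,\mu_*\ell_j/A$. It exceeds $\ell_{j+k}$ if $k$ is large in terms of $\vartheta$. It exceeds $\int\|w\|_\infty\le C_*\lambda^{-\alpha}\ell_j$ if $G$ is large. Poincaré's inequality then gives
$$\|(1-\Pi_{j+k})f_s\|_2\le C\Lambda/\sqrt{\log(1/\vartheta)}.$$
Choose $\vartheta=\vartheta(\Lambda)$ to make this at most $\eta/10$. This determines $k(\Lambda)$. The same argument applies to the adjoint.

Thus $\|R(1-\Pi_{j+k})\|$ and $\|(1-\Pi_{j+k})R'\|$ are at most $\eta/10$. For large $G$ so is $\|\Pi_{j+k}Z-\Pi_{j+k}\|$, by (3.6). By (3.1), $\|H-BR\,\Pi_jR'B'\|\le3\eta/10$. Then (3.8) gives $\|H-\Pi_j\|\le\eta/2$, and (3.10) finishes the proof. ∎

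### 3.4 The density bound and total dissipation

Let $j_0$ be the smaller of the two values of $j_*$. Then $\ell_{j_0}\asymp\sqrt{\kappa\tau_{j_0}}$. Frames preserve $L^q$ norms, so for $j\le j_0$ every $j$-cycle satisfies, in the original coordinates,
$$\|P_If\|_2\le A^{-d}\|f\|_2+\ell_j^{-d/2}\|f\|_1 .\tag{3.12}$$
Every time lies in a nested chain of cycles whose indices increase by $1$ or $G$. By passing to subcycles, we see that every interval of length $C_G\tau_j$ contains a $j$-cycle.

Apply (3.3) for a time $\tau_{j_0}$, and then (3.12) with indices $j_0,j_0-1,\dots,j$. Between these cycles use contractivity in $L^1$ and $L^2$. This gives
$$\|P_{s,t}\|_{L^1\to L^2}\le C_G\ell_j^{-d/2}\qquad(j\le j_0,\ t-s\ge C_G\tau_j).$$
The same holds for the adjoint, and composing proves (D) for $t-s\ge C_G\tau_{j_0}$. For shorter times $\mathcal L\asymp\sqrt{\kappa(t-s)}$, and (3.3) suffices. Hence (D) and (R) hold.

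For primary cycles, (3.9), (3.11) and Lemma 6 give
$$\varepsilon_j\le\varepsilon_{j+1}/A+C_G\mu_j^{\alpha/2}\quad(j<j_*),\qquad \varepsilon_{j_*}\le C_G\mu_{j_*}^{\alpha/2}.$$
Since $\mu_j^{\alpha/2}\le\kappa^{\alpha/4}A^{j/2}$, we obtain $\varepsilon_0\le C_G\kappa^{\alpha/4}$.

Take an integer $q\ge4p/\alpha$. An interval of length $T=q+3$ contains $q$ consecutive $0$-cycles, with unit time left on each side. Using (D) on both sides, its operator maps mean-zero measures to $L^\infty$ with norm $O(\kappa^p)$.

At the end of the proof we replace $u(t,x)$ by $Tu(Tt,x)$. This gives total dissipation in unit time and changes only the constants in (D), (R) and (OC).

### 3.5 The endpoint estimate

Write $\Omega^j=\Omega_{\ell_j}$. The square of $\Omega_r(f)$ is comparable to $r^{-d}\int_{\mathbb T^d}\int_{|h|\le r}|f(x+h)-f(x)|^2$. So a volume-preserving change of variables alters $\Omega_r$ by a factor controlled by its bi-Lipschitz constant.

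Call $j$ *inertial* if $\mu_j\le\lambda^{-1/\alpha}$ for both types of cycle. For large $G$, an inertial $j$ satisfies $j\le j_0$ and $\delta_j\le C_*/\lambda$.

Let $I=[t_0,t_1]$ be a $j$-cycle with $j$ inertial, and work in its frame. We claim that for $g=\Pi_jg$, $\sigma\in I$ and stationary $Y$,
$$\mathbb E|g(Y_{t_1})-g(Y_\sigma)|^2\le C_*\lambda^{-1}\Omega^j(g)^2.\tag{3.13}$$
Let $p_z$ be the largest probability of moving from a uniform point of a cell to the translate of that cell by $\ell_jz$, where $z\in\mathbb Z^d$. The left side of (3.13) is at most $C\sum_z|z|^2p_z\,\Omega^j(g)^2$. By (3.8), $p_z\le12\delta_j$ for $z\ne0$.

By (2.4) and (3.2), the field generating the frame has Lipschitz constant at most $C_*/|I|$. So (2.3) and (3.5) give $p_z\le C\exp(-|z|^2/(C_*\mu_j^2))$ for $|z|\ge C_*$. Summing over $z$ proves (3.13).

Let $f_\sigma$ solve (2.2) on $I$, and put $g=\Pi_jf_{t_1}$. The quadratic form $\mathcal D(f)=\|f\|_2^2-\|P_If\|_2^2$ is nonnegative, so its square root is a seminorm. Lemma 6 gives
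$$\|f_{t_1}-g\|_2\le2\mathcal D(f_{t_1}-g)^{1/2}.$$
Both $\mathcal D(g)$ and $\|P_{\sigma,t_1}g-g\|_2^2$ are at most the right side of (3.13). With $D_I=\mathcal D(f_{t_1})$, it follows that
$$\|f_\sigma-g\|_2\le2D_I^{1/2}+C_*\lambda^{-1/2}\Omega^j(g).$$
Now $\Omega^j(g)\le\Omega^j(f_\sigma)+2\|f_\sigma-g\|_2$. Since $g$ is constant on cells, we also have $\Omega^{j+i}(g)\le CA^{-i/2}\Omega^j(g)$. For large $G$ these inequalities yield
$$\Omega^{j+i}(f_\sigma)\le CD_I^{1/2}+\big(CA^{-i/2}+C_*\lambda^{-1/2}\big)\Omega^j(f_\sigma).\tag{3.14}$$

Removing the $2$-bi-Lipschitz factor $\Xi^I$ from the frame changes only $C$ and $C_*$. So (3.14) holds in the original coordinates for primary cycles, and in the coordinates given by $F_\sigma$ for secondary cycles. Put $\gamma=(2-\alpha)/4$. Taking $A$ and later $G$ large, the bracket in (3.14) is at most $A^{-\gamma i}$ for $i\in\{1,G\}$.

Now let $f_\sigma=P_{\sigma,t}f$ in the original coordinates, with $\|f\|_2=1$. Define
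$$D_i(\sigma)=\|f_{\sigma+2\tau_i}\|_2^2-\|f_{\sigma-2\tau_i}\|_2^2\quad\text{if }\sigma+2\tau_i\le t,$$
and $D_i(\sigma)=1$ otherwise. The energy is monotone, so $\int_{t-1}^tD_i\le6\tau_i$.

Iterate (3.14) along the chain of cycles containing $\sigma\in[t-1,t]$, using the trivial bound for cycles that extend beyond $t$. The chain passes from primary to secondary at most once, at the cost of one constant factor. For inertial $j$ we obtain
$$\Omega^j(f_\sigma)\le C_G\sum_{i\le j}A^{-\gamma(j-i)}D_i(\sigma)^{1/2}.$$
Since $\gamma>(1-\alpha)/2$, Minkowski's inequality gives $\int_{t-1}^t\Omega^j(f_\sigma)^2\,d\sigma\le C_G\tau_j$.

For non-inertial $j$, the energy identity bounds this integral by $\ell_j^2/\kappa\le C_G\tau_j$. This proves (OC), and with it Theorem 1. ∎

## 4. Proof of Theorem 2

The plan is to make one cycle at each scale act almost like a heat kernel. Then $N$ consecutive cycles reduce oscillations by $N^{-1/2}$, which is exactly the Obukhov–Corrsin scaling. The notation specific to Section 3 is now discarded.

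### 4.1 Construction

Fix an integer $J$ with $J(1-\alpha-2\beta)\ge100$ and $J\alpha\ge1$. For a large integer $A$, put
$$\lambda=A^J,\qquad N=\lambda^{1-\alpha}\ge A^{100},\qquad\Gamma=A^{12},\qquad n=A^{13},\qquad\ell_m=\lambda^{-m}.$$
We write $X\lesssim Y$ for $X\le C(\log A)^CY$, with $C=C(d,\alpha,J)$. Operator norms are on $L^\infty(\mathbb R^d)$.

Let $\phi_*$ be the quantile function of the normal law $\mathcal N(0,2)$, extended with period $1$. Truncate it at $\pm\log A$ and mollify at scale $A^{-4}$. The truncation has total variation $4\log A$ per period. So the result $\phi$ has mean zero and satisfies
$$\|\phi^{(i)}\|_\infty\lesssim A^{4i}\quad(i=0,1,2),\qquad\|\phi-\phi_*\|_{L^2(0,1)}\lesssim A^{-2}.$$

The *$m$-cycles* are the intervals $[z\tau_m,(z+1)\tau_m]$, $z\in\mathbb Z$, where $\tau_0=1$. Each is divided according to the word $\mathsf B_J$, defined by
$$\mathsf B_i=(\mathsf B_{i-1}\mathsf K_{i,1}\mathsf B_{i-1})\cdots(\mathsf B_{i-1}\mathsf K_{i,d}\mathsf B_{i-1})\qquad(1\le i\le J).$$
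Here $\mathsf B_0$ is a *calm block of level $m$*, made of $N_m$ consecutive $(m+1)$-cycles. Each $\mathsf K_{i,k}$ is a window of size $\ell_m$ whose $n$ slots are $(m+1)$-cycles. We take $N_m$ maximal subject to $\tau_{m+1}\ge\ell_{m+1}^{1-\alpha}$. Then $\ell_m^{1-\alpha}\le\tau_m\le2\ell_m^{1-\alpha}$ and $N_m\asymp N$.

Fix a smooth probability density $\zeta$ supported in $(0,1)$. A window $K=[t_0,t_1]$ of type $\mathsf K_{i,k}$ carries the shear
$$v_K=\frac1{|K|}\zeta\Big(\frac{t-t_0}{|K|}\Big)R_i\,\phi(x_{k+1}/r_i)\,e_k,\qquad R_i=A^i\ell_{m+1},\quad r_i=R_i/A^2,$$
where $x_{d+1}=x_1$. Its flow satisfies $\operatorname{Lip}(S_t^{\pm1})\lesssim A^6$, and $|K|\|\nabla^2v_K\|_\infty\lesssim A^{11}/\ell_{m+1}$. So for large $A$ these windows form a schedule. Let $u$ be its field.

Unless stated otherwise, operators on parts of a cycle $I$ are taken in the frame $\Xi^I$. There $\|\mathbf a-\mathrm{Id}\|_\infty\le C/A$ by (2.4). The cycles making up a calm block of $I$ share this frame.

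Put $L_m=(\ell_m^2+\kappa\tau_m)^{1/2}$ and $\mu_m=\sqrt{\kappa\tau_m}/\ell_m$. Call the $d$ windows $\mathsf K_{J,k}$ the *top* windows of a cycle. An $m$-cycle $I$ contains at most $C\tau_m/\tau_{m'}$ windows of size $\ell_{m'}$. Since $\lambda^\alpha\ge A$,
$$\sum_{K\subset I,\ K\text{ not a top window of }I}\int\|v_K\|_\infty\lesssim\ell_m/A.\tag{4.1}$$

A Markov operator has *range $r$* if, from every starting point, its displacement $\xi$ satisfies $\mathbb P(|\xi|>zr')\le2e^{-z^2}$ for all $z>0$, with some $r'\lesssim r$. By (2.3) and (4.1):

- Any part of an $m$-cycle has range $L_m$.
- A block $\mathsf B_{J-1}$ has range $\ell_m/A+\sqrt{\kappa\tau_m}$.
- On a window of size $\ell_m$, $Z_{s,t}$ has range $A^{19}L_{m+1}$. Indeed, each of the $n$ slots has range $L_{m+1}$ in its own frame, and that frame differs from the moving frame by a fixed map with bi-Lipschitz constant $\lesssim A^6$.

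If $P,P'$ have range $r$ and $\|P-P'\|\lesssim\varepsilon$ with $\varepsilon\ge1/A$, then
$$\|Pf-f\|_\infty\lesssim\omega_r(f),\qquad\|(P-P')f\|_\infty\lesssim\varepsilon\,\omega_r(f).\tag{4.2}$$
For the second bound, subtract the value of $f$ at the starting point and cut off at distance $r'\log A$.

Define
$$\varepsilon_m=A^{-1}+\sup_B\big\|P_B-e^{N_mL_{m+1}^2\Delta}\big\|,$$
where $B$ runs over calm blocks of level $m$. We will show that $\varepsilon_m\le A^{-1/2}$ for all $m$.

### 4.2 Cycles are close to heat kernels

Fix $m$, and write $L=L_m$ and $\varepsilon=\varepsilon_m$. Put $\rho_0^2=N_mL_{m+1}^2$ and $\rho_i^2=2d\rho_{i-1}^2+R_i^2$. Then $\rho_i\ge A^i\ell_{m+1}$, and
$$\rho:=\rho_{J-1}\asymp\ell_m/A+\sqrt{\kappa\tau_m},\qquad\rho_J^2=L^2(1+O(A^{-2})).$$

**Lemma 7.** In an $m$-cycle $I$, the operator $H$ of any triple $\mathsf B_{i-1}\mathsf K_{i,k}\mathsf B_{i-1}$ satisfies
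$$\|H-e^{2\rho_{i-1}^2\Delta+R_i^2\partial_k^2}\|\lesssim\varepsilon.$$
The operator $Q$ of any block $\mathsf B_i$ satisfies $\|Q-e^{\rho_i^2\Delta}\|\lesssim\varepsilon$. In particular, $\|P_I-e^{L^2\Delta}\|\lesssim\varepsilon$.

*Proof.* Induct on $i$. The claim for $\mathsf B_0$ holds by definition, and the claim for $\mathsf B_i$ follows from that for triples. By (2.5) and induction, $\|H-\bar QZS\bar Q\|\lesssim\varepsilon$, where $\bar Q=e^{\rho_{i-1}^2\Delta}$.

First we remove $Z$. Let $g=\bar Q(x,\cdot)$, and let $Y^y$ have law $Z(y,\cdot)$. Invariance of Lebesgue measure gives
$$\|Z^*g-g\|_1\le\int\mathbb E|g(y)-g(Y^y)|\,dy=2\int\mathbb E\big(g(y)-g(Y^y)\big)_+dy .$$
The Gaussian $g$ satisfies
$$(g(y)-g(y'))_+\le Cg(y)\Big(1+\frac{|y-x|}{\rho_{i-1}}\Big)\frac{|y-y'|}{\rho_{i-1}}.$$
Hence $\|\bar QZ-\bar Q\|\lesssim A^{19}L_{m+1}/\rho_0\lesssim1/A$.

Next let $\Pi$ average in the variable $x_{k+1}$ over the intervals $[zr_i,(z+1)r_i]$. Both $\|\bar Q(1-\Pi)\|$ and $\|(1-\Pi)\bar Q\|$ are at most $Cr_i/\rho_{i-1}\le C/A$. Moreover, we have the exact identity
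$$\Pi S\Pi=M_\phi\Pi,\qquad M_\phi f:=\int_0^1f(\cdot+R_i\phi(\xi)e_k)\,d\xi.\tag{4.3}$$
So $\|\bar QS\bar Q-\bar QM_\phi\bar Q\|\le C/A$.

Finally $M_{\phi_*}=e^{R_i^2\partial_k^2}$, and $\|(M_\phi-M_{\phi_*})\bar Q\|\le C(R_i/\rho_{i-1})\|\phi-\phi_*\|_1\lesssim1/A$. ∎

Let $r=r_J$. Let $Q$ belong to a block $\mathsf B_{J-1}$ and $H$ to a triple with $i=J$. Lemma 7 and (4.2) give
$$\begin{aligned}\omega_r(Qf)&\lesssim\varepsilon\,\omega_\rho(f),\\ \omega_\rho(Hf)&\lesssim\omega_\rho(f)+\varepsilon\,\omega_L(f),\\ \omega_\rho(P_If)&\lesssim(\varepsilon+\rho/L)\,\omega_L(f).\end{aligned}\tag{4.4}$$

### 4.3 The error is in divergence form

The error in Lemma 7 is too large to be summed over $N$ cycles. The next lemma supplies the missing cancellation. For a Schwartz function $g$, put
$$|g|_\sharp=L\int\sup_{|z|\le L}|\nabla g(x+z)|\,dx.$$
This quantity does not increase under convolution with a probability measure.

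**Lemma 8.** For an $m$-cycle $I$ and bounded $f$,
$$|\langle g,(P_I-e^{L^2\Delta})f\rangle|\lesssim|g|_\sharp\big(\varepsilon\,\omega_\rho(f)+(\varepsilon^2+A^{-1})\,\omega_L(f)\big).$$

*Proof.* Write $P_I=\prod_{k=1}^d(Q_kZ_kS_kQ_k')$ along the top triples. Compare each factor $Q_k,Z_k,Q'_k$, acting on an interval $[s,t]$, with $e^{\kappa(t-s)\Delta}$. Compare $S_k$ with $e^{\ell_m^2\partial_k^2}$. The product of the comparison operators is exactly $e^{L^2\Delta}$.

Telescope, with comparison operators on the left and true operators on the right. The former do not increase $|g|_\sharp$. The latter have range $L$, so they multiply $\omega_L$ by $\lesssim1$. It therefore suffices to treat one factor at a time.

*The factors $Q$ and $Z$.* Let $f_\sigma$ solve (2.2) with $f_t=f$, and put $g_\sigma=e^{\kappa(\sigma-s)\Delta}g$. Up to sign, the error is
$$\int_s^t\big(\langle w\cdot\nabla g_\sigma,f_\sigma\rangle+\kappa\langle\nabla g_\sigma,(\mathbf a-\mathrm{Id})\nabla f_\sigma\rangle\big)\,d\sigma.\tag{4.5}$$

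Each shear involved has the form $v=\psi'(x_{k+1})e_k$ with $\|\psi\|_\infty\le L\|v\|_\infty$. For Lipschitz $f$,
$$\langle v\cdot\nabla g,f\rangle=\int\psi\,(\partial_{k+1}g\,\partial_kf-\partial_kg\,\partial_{k+1}f).$$
Apply this to $e^{L^2\Delta}f$, and bound $f-e^{L^2\Delta}f$ in the sup norm. This gives
$$|\langle v\cdot\nabla g,f\rangle|\le C\|v\|_\infty\|\nabla g\|_1\,\omega_L(f).$$
By a change of variables, the same bound holds for a volume-preserving push-forward $F_*v$, with an extra factor $C\operatorname{Lip}(F)^2$.

The drift $w$ is a sum of such push-forwards. The total of $\operatorname{Lip}(F)^2\int\|v_K\|_\infty$ is $\lesssim L/A$ for $Q$, by (4.1). For $Z$ it is $\lesssim A^{12}n\ell_{m+1}\le L/A$. So the first term of (4.5) is $\lesssim A^{-1}|g|_\sharp\omega_L(f)$.

For the second term, let $\Lambda^{-1}\le\mathbf a\le\Lambda$, where $\Lambda\le4$ for $Q$ and $\Lambda\lesssim A^{12}$ for $Z$. In both cases $\int\|w\|_\infty\lesssim L$ and $\Lambda\kappa(t-s)\lesssim L^2$.

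Let $\square$ be a cube of side $L$. By (4.2), on $2\square$ the solution stays within $\lesssim\omega_L(f)$ of a constant $c$. Test (2.2) with $\chi^2(f_\sigma-c)$, where $\chi$ is a cutoff for $\square$. This gives
$$\kappa\int_s^t\!\!\int_\square|\nabla f_\sigma|^2\lesssim\Lambda L^d\omega_L(f)^2 .$$
Since $\kappa(t-s)\le L^2$, the Gaussian tails give $\sum_\square L^d\sup_\sigma\sup_\square|\nabla g_\sigma|\le C|g|_\sharp/L$ over a tiling by such cubes. By Cauchy–Schwarz on each cube, the second term of (4.5) is
$$\lesssim\|\mathbf a-\mathrm{Id}\|_\infty\frac{\sqrt{\Lambda\kappa(t-s)}}L\,|g|_\sharp\,\omega_L(f).$$
The prefactor is $\lesssim1/A$ for $Q$. For $Z$ it is $\lesssim A^{18}\sqrt{n/N}\le1/A$.

*The factor $S_k$.* Put $E=S_k-M_{\phi_*}$, and let $\tilde f$ be the function on which it acts. We have $\|E^*g\|_1\lesssim|g|_\sharp$ and $\|Eh\|_\infty\lesssim\omega_L(h)$ for all bounded $h$. By (4.3),
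$$\langle g,E\tilde f\rangle=\langle g,E(\tilde f-\Pi\tilde f)\rangle+\langle g-\Pi g,E\Pi\tilde f\rangle+\langle g,(M_\phi-M_{\phi_*})\Pi\tilde f\rangle .$$
The first two terms are $\lesssim|g|_\sharp(\omega_r(\tilde f)+A^{-2}\omega_L(\tilde f))$. Since $\phi$ and $\phi_*$ have the same mean, the third equals
$$-\int_0^1\!\int_{\ell_m\phi_*(\xi)}^{\ell_m\phi(\xi)}\big\langle\partial_kg,\ \Pi\tilde f(\cdot+ze_k)-\Pi\tilde f\big\rangle\,dz\,d\xi .$$
This is $\lesssim\|\phi-\phi_*\|_2\,|g|_\sharp\,\omega_L(\tilde f)$.

Finally, $\tilde f=Q'_kH_{k+1}\cdots H_df$, where the $H$'s are the later top triples. So (4.4) gives $\omega_r(\tilde f)\lesssim\varepsilon\,\omega_\rho(f)+\varepsilon^2\omega_L(f)$. ∎

### 4.4 Calm blocks

**Lemma 9.** Suppose $m\ge1$ and $\varepsilon_m\le A^{-1/2}$. Let $P$ be the operator of $q$ consecutive $m$-cycles in a calm block of level $m-1$. Then
$$\omega_{L_m}(Pf)\le2\omega_{L_m}(f),\qquad\omega_{L_m}(Pf)\le C(1+q)^{-1/2}\omega_{L_{m-1}}(f).\tag{4.6}$$
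Moreover,
$$\varepsilon_{m-1}\lesssim A^{-1}+\varepsilon_m^2+\varepsilon_m\min(1,\mu_m).\tag{4.7}$$

*Proof.* Number the cycles from the last one. Put $f_0=f$, $f_j=P_jf_{j-1}$, $G=e^{L^2\Delta}$, $E_j=P_j-G$ and $o_j=\omega_L(f_j)$. Then
$$f_q=G^qf+\sum_{j=1}^qG^{q-j}E_jf_{j-1}.\tag{4.8}$$
For $i\ge1$, the kernel $g$ of $G^i$ satisfies $|g|_\sharp\le Ci^{-1/2}$, and $|g(\cdot+h)-g|_\sharp\le C/i$ for $|h|\le L$. Apply Lemma 8 to the terms with $j<q$, and Lemma 7 with (4.2) to the term $j=q$. For some $C'\lesssim1$, we get
$$o_q\le\omega_L(G^qf)+C'\varepsilon\sum_{j=1}^q\frac{o_{j-1}}{q-j+1}.$$
For $\gamma\in\{0,\frac12\}$ and $q\le N_{m-1}$,
$$\sum_{j=1}^q\frac{j^{-\gamma}}{q-j+1}\le C(1+q)^{-\gamma}\log N.$$
For large $A$, the product $C'\varepsilon\log N$ is small. By induction on $q$, the bounds $\omega_L(G^qf)\le M(1+q)^{-\gamma}$ therefore imply $o_q\le2M(1+q)^{-\gamma}$.

These bounds hold with $\gamma=0$ and $M=\omega_L(f)$. Since $\sqrt qL\le L_{m-1}$, they also hold with $\gamma=\frac12$ and $M=C\omega_{L_{m-1}}(f)$. This proves (4.6).

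Now take $\|f\|_\infty\le1$ and $q=N_{m-1}$, so that $o_j\le C(1+j)^{-1/2}$. The terms $j=1$ and $j=q$ in (4.8) are $\lesssim N^{-1/2}$. For $1<j<q$, (4.4) gives $\omega_\rho(f_{j-1})\lesssim(\varepsilon+\rho/L)o_{j-2}$. By Lemma 8, the $j$-th term is then
$$\lesssim(\varepsilon^2+\varepsilon\rho/L+A^{-1})\,j^{-1/2}(q-j)^{-1/2}.$$
Summing over $j$ and using $\rho/L\lesssim A^{-1}+\min(1,\mu_m)$ proves (4.7). ∎

**Lemma 10.** For large $A$, we have $\varepsilon_m\le A^{-1/2}$ for all $m$ and all $\kappa\in(0,1]$.

*Proof.* First suppose $\mu_m\ge\lambda^2$, which holds for all large $m$. Let $B=[s,t]$ be a calm block of level $m$, with frame $\Xi$ generated by $u'$. On $B$,
$$\tau_m\|\nabla u'\|_\infty\le C/A,\qquad\tau_m\|u-u'\|_\infty\lesssim\lambda\ell_m\le\lambda^{-1}\sqrt{\kappa\tau_m}.$$
Start from $X_s=\Xi_s(y)$. By Grönwall's inequality, the drift $b$ of the process $X_\sigma-\Xi_\sigma(y)$ satisfies $\kappa^{-1}\mathbb E\int_s^t|b|^2\lesssim A^{-2}$. By Girsanov's theorem and Pinsker's inequality, the density of this process at time $t$ is within $\lesssim1/A$, in $L^1$, of the kernel $g$ of $e^{\kappa|B|\Delta}$.

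Hence the density of $Y_t$ is equally close to $z\mapsto g(\Xi_t(z)-\Xi_t(y))$. By (2.4), this function is within $C/A$ of $g(z-y)$ in $L^1$. Also $N_mL_{m+1}^2=\kappa|B|(1+\mu_{m+1}^{-2})$. Thus $\varepsilon_m\lesssim1/A$.

Now descend in $m$ using (4.7). Since $\mu_{m+1}/\mu_m\ge\lambda^{1/2}$, at most six steps lead to a level with $\mu_m\le1/A$. These steps cost only a bounded power of $\log A$. At every later step, $\varepsilon_m\le A^{-1/2}$ and (4.7) give $\varepsilon_{m-1}\lesssim1/A$ with a fixed implicit constant. So $\varepsilon_{m-1}\le A^{-1/2}$. ∎

### 4.5 The Hölder estimate

Return to the original coordinates and let $f_\sigma=P_{\sigma,t}f$. Suppose $\sigma+\tau_m\le t$, and let $[t_0,t_1]$ be the first calm block of level $m$ that starts at or after $\sigma$. Then $t_1\le\sigma+\tau_m$. Frames are $2$-bi-Lipschitz, so (4.6) gives
$$\omega_{L_{m+1}}(f_{t_0})\lesssim N^{-1/2}\omega_{L_m}(f_{t_1}).$$

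The interval $[\sigma,t_0]$ consists of at most part of one calm block, followed by at most one window or part of one.

- The calm part multiplies $\omega_{L_{m+1}}$ by $\lesssim1$. This follows from (4.6) for its whole cycles and from (4.2) for a partial cycle.
- The window multiplies $\omega_{L_{m+1}}$ by $\lesssim A^6\cdot A^{19}\cdot A^6$, by (2.5) and the range of $Z$.

Since $A^{50}N^{-1/2}\le\lambda^{-\beta}$, for large $A$ we conclude that
$$\omega_{L_{m+1}}(f_\sigma)\le\lambda^{-\beta}\sup_{\sigma\le\sigma'\le\sigma+\tau_m}\omega_{L_m}(f_{\sigma'}).\tag{4.9}$$

Fix such an $A$; constants may now depend on it. Given $s<t\le s+1$, let $m_0$ be minimal with $2\tau_{m_0}\le t-s$. Then $L_{m_0}\asymp\mathcal L$ and $\sum_{m\ge m_0}\tau_m\le t-s$. Iterating (4.9) and using (2.1) gives
$$\omega_{L_m}(f_s)\le C\lambda^{-\beta(m-m_0)}\omega_{\mathcal L}(f)\qquad(m\ge m_0).$$
Since $L_{m+1}\ge L_m/\lambda$ and $L_m\to0$, this yields
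$$\omega_r(\theta(t))\le C(r/\mathcal L)^\beta\,\omega_{\mathcal L}(\theta(s))\qquad(0<r\le\mathcal L).\tag{4.10}$$
Together with (2.1), it proves the first two bounds in (1.1).

### 4.6 The remaining assertions

For bounded data, let $M=\sup_{s<t\le s+1}\mathcal L^d\|\theta(t)\|_\infty$, which is finite. We have $\|\theta(t)\|_\infty\le Cr^{-d}\|\theta(s)\|_1+\omega_r(\theta(t))$. Take $r=\eta\mathcal L$ and apply (4.10) on $[\frac{s+t}2,t]$. This gives
$$M\le C\eta^{-d}\|\theta(s)\|_1+C\eta^\beta M.$$
Choosing $\eta$ small proves (D), and measures follow by approximation. Then (R) and the third bound in (1.1) follow.

Let $p(x,dy)$ be the probability kernel with $\theta(t,x)=\int\theta(s,y)\,p(x,dy)$. Let $\mathsf v(x)$ be the variance of $\theta(s)$ under $p(x,\cdot)$. Invariance of Lebesgue measure gives the fluctuation–dissipation relation of [DE],
$$\int\mathsf v=\|\theta(s)\|_2^2-\|\theta(t)\|_2^2.$$
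By (4.10) there is $c>0$ such that, for $|h|\le c\mathcal L$, the measures $p(x,\cdot)$ and $p(x+h,\cdot)$ have a common part $\nu$ of mass at least $1/2$. The triangle inequality in $L^2(\nu)$ gives
$$|\theta(t,x)-\theta(t,x+h)|\le\sqrt{2\mathsf v(x)}+\sqrt{2\mathsf v(x+h)}.$$
Hence
$$\Omega_{c\mathcal L}(\theta(t))^2\le8\big(\|\theta(s)\|_2^2-\|\theta(t)\|_2^2\big).\tag{4.11}$$

For mean-zero data, $\|\theta(t)\|_2\le C\mathcal L^{-1}\Omega_{c\mathcal L}(\theta(t))$. With (4.11), this gives the dissipation bound in Theorem 2.

Finally, (OC) is trivial for $r>c$. For $r\le c$ put $\tau=(r/c)^{1-\alpha}$. Apply (4.11) on $[\sigma-\tau,\sigma]$ when $\sigma\ge s+\tau$, and use $\Omega_r(\theta(\sigma))\le2\|\theta(s)\|_2$ otherwise. The energy differences telescope on integration, so
$$\int_s^{s+1}\Omega_r(\theta(\sigma))^2\,d\sigma\le12\tau\|\theta(s)\|_2^2.$$
This is (OC), and Theorem 2 is proved. ∎
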